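\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ent}{\mathsf{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Pinned distances at the exponent $d/2$ in $\F_p^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the pinned Erd\H{o}s--Falconer conjecture over prime fields can fail only for sets that concentrate on a flat where the quadratic form has absolutely bounded rank. In particular, let $d$ be sufficiently large, of either parity. If $E\subseteq\F_p^d$ has at least $p^{d/2}\log^3p$ points and no hyperplane contains more than $|E|/\log^3p$ of them, then almost all distances occur from almost all points of $E$. The exponent $d/2$ is optimal. We also obtain the localized spherical extension estimate conjectured by Pham and Xue for sets that are far from half-dimensional flats. The main new tool is a sum-product theorem for approximate groups whose constants do not depend on the dimension.
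\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Fix an odd prime $p$ and an integer $d\ge2$. We work in $V=\F^d$, where $\F=\F_p$, with a nondegenerate quadratic form $Q$ and the symmetric bilinear form $B$ satisfying $B(x,x)=Q(x)$. For a set $E\subseteq V$ and a pin $y\in V$, put
\[
 \Delta_y(E)=\{Q(x-y):x\in E\},\qquad
 \nu_y(t)=|\{x\in E:Q(x-y)=t\}|.
\]
A \emph{flat} is a coset $x+H$ of a linear subspace, and its \emph{rank} is the rank of $B$ on $H$. Constants in $\lesssim$ and $O(\cdot)$ are absolute unless a subscript says otherwise.

Iosevich and Rudnev~\cite{IR} showed that $Cp^{(d+1)/2}$ points determine every distance. Chapman, Erdo\u{g}an, Hart, Iosevich, and Koh~\cite{CEHIK} obtained the same exponent for the pinned problem, and the exponent $d^2/(2d-1)$ for Cartesian products. For arbitrary sets, $(d+1)/2$ is optimal in odd dimensions~\cite{HIKR}. In even dimensions the conjectured exponent is $d/2$, and Pham, Shen, Tran, and Xue~\cite{PSTX} recently proved the unpinned conjecture over prime fields.

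The pinned conjecture is open. The best known exponent is $d/2+1/4$ for a positive proportion of the distances. It is due to Murphy, Petridis, Pham, Rudnev, and Stevens~\cite{MPPRS} in the plane and to Pham, Shen, and Xue~\cite{PSX} in every even dimension. In their work on the sharp spherical extension theorem, Pham and Xue~\cite{PX} obtained almost all distances from almost all pins at the exponent $d/2+1/3$. They also showed that a conjectural localized extension estimate would lower this exponent to $d/2+\varepsilon$; see \cite[Section~7]{PX}.

Our main result gives that conclusion, without assuming their conjecture, for every set that does not concentrate on a flat of bounded rank.

\begin{theorem}\label{thm:main}
There is an absolute constant $r_0$ with the following property. Fix $d$ and let $p\to\infty$. Suppose that $E\subseteq\F_p^d$ satisfies
\[
 |E|\ge p^{d/2}\log^3p,
\]
and that each flat of rank at most $r_0$ contains at most $|E|/\log^3p$ points of $E$. Then all but $o(|E|)$ points $y\in E$ satisfy $|\Delta_y(E)|=(1-o(1))p$. The error terms depend only on $d$ and $p$.
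\end{theorem}

When $d>r_0$, a flat of rank at most $r_0$ lies in a hyperplane. This gives the following form of the theorem.

\begin{corollary}\label{cor:main}
Let $d>r_0$. If $|E|\ge p^{d/2}\log^3p$ and each hyperplane contains at most $|E|/\log^3p$ points of $E$, then the conclusion of Theorem~\ref{thm:main} holds.
\end{corollary}

The hyperplane condition holds, for example, for every product $A_1\times\dots\times A_d$ with $\min|A_i|\ge\log^3p$.

The size condition is optimal up to the logarithm. For the sum of squares, take $E=\{1,\dots,n\}^d$ with $n=\lfloor\sqrt{p/(2d)}\rfloor$. This set has $\gtrsim_dp^{d/2}$ points and satisfies the hyperplane condition, but all its distances lie in $[0,p/2]$.

Some hypothesis on flats is necessary in odd dimensions. If $W$ is a maximal totally isotropic subspace and $v\in W^\perp\setminus W$, then $W+\{v,2v,\dots,Lv\}$ has $Lp^{(d-1)/2}$ points and at most $L$ distances. It lies in a flat of rank one. More generally, distances in a flat of rank $r$ factor through a quadratic space of dimension $r$. Theorem~\ref{thm:main} therefore says that any obstruction to the exponent $d/2$ concentrates on a cylinder over a space of bounded dimension.

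The analytic part of the proof is an estimate for two sets. Call $F\subseteq V$ \emph{$C$-spread} if every flat of dimension $\lfloor d/2\rfloor$ contains at most $p^{d/2-C}$ points of $F$.

\begin{theorem}\label{thm:variance}
There is an absolute constant $C_0$ such that, whenever $|E|\ge p^{d/2}$ and $F$ is a $C_0$-spread set with $|F|\le|E|$,
\[
 \frac p{|E|^2}\sum_{y\in F}\sum_{t\in\F}\Bigl(\nu_y(t)-\frac{|E|}p\Bigr)^2
 \lesssim\frac{p^d\log^2p}{|E|}+|F|\Bigl(\frac{p^{d/2}}{|E|}\Bigr)^{1/3}.
\]
\end{theorem}

No structural assumption is made on $E$. If $|E||F|/(p^d\log^2p)\to\infty$, the right side is $o(|F|)$. The distances from almost every pin in $F$ are then asymptotically equidistributed.

The same method applies to the localized extension conjecture. Let $d\sigma_j$ be the uniform probability measure on $S_j=\{Q=j\}$, let $\chi(t)=e^{2\pi it/p}$, and write $(f\,d\sigma_j)^\vee(x)=\int f(\xi)\chi(B(x,\xi))\,d\sigma_j(\xi)$.

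\begin{theorem}\label{thm:local}
For every $\varepsilon>0$ there is $C=C(\varepsilon)$ such that, for every $C$-spread set $F$, every $j\ne0$, and every function $f$ on $S_j$,
\[
 \sum_{x\in F}|(f\,d\sigma_j)^\vee(x)|^2
 \lesssim_\varepsilon\Bigl(1+p^{\varepsilon}\frac{|F|}{p^{d/2}}\Bigr)\|f\|_{L^2(S_j,d\sigma_j)}^2.
\]
\end{theorem}

At the critical size $|F|=p^{d/2}$ the constant is $O_\varepsilon(p^\varepsilon)$, as conjectured in~\cite{PX}. The constant proved there for arbitrary sets is $O_d(p^{1/2})$.

\subsection{Main ideas}

Let $U_\tau$ be the Schr\"odinger group of $Q$. Up to normalization, the numbers $U_\tau\1_E(y)$ are the Fourier coefficients of $\nu_y$. We must show that few of them are large.

\paragraph{Approximate groups have few dilates.}
Suppose that a $K$-approximate group is commensurable with $K^\eta$ of its scalar dilates. We show that it is governed by a subspace, with a loss $p^{C(\eta)}$ that depends neither on $K$ nor on the dimension. For large $K$ we use the joints argument~\cite{GK,KSS,Qu}. For small $K$ we interpolate in a slope variable, as Lewko did in his proof of the Szemer\'edi--Trotter theorem~\cite{Le}. We then apply a zero estimate in the manner of Masser--W\"ustholz~\cite{MW} and Philippon~\cite{Ph}.

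\paragraph{Resonant times.}
For a given precision $R$, we partition a set of about $p^{d/2}$ points into pieces of small doubling and a negligible remainder. The block of $U_\tau$ between two pieces is large only when one piece, dilated by $(2\tau)^{-1}$, is approximately dual to the other. Two such times give two commensurable dilates. For a spread set, each block is therefore large at no more than $R^\eta$ times.

\paragraph{Why a crude bound gives the exact exponent.}
Consider the normalized coefficients of size $\alpha$. The Hal\'asz--Montgomery duality argument~\cite{Mo} and a count of common neighbours show that either their square sum is acceptable or they occupy only $\alpha^{-O(1)}$ times. In the second case we may take $R=\alpha^{-O(1)}$ instead of a power of $p$. The sum of their absolute values is then $O(R^\eta)$ for an average pin. Passing to the square sum gains a factor $\alpha$, which absorbs this loss.

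\paragraph{Sets that are not spread.}
Most of the remaining bad pins lie in $p^{O(1)}$ cosets of a single flat of bounded rank. Parseval's identity shows that their image in the quotient determines few directions from each point. Beck's argument~\cite{Be} and an entropy inequality then place a positive proportion of that image in a flat of bounded dimension.

Section~\ref{sec:prelim} collects the standard tools. The theorem on dilates is proved in Section~\ref{sec:dilates} and applied to the matrices $U_\tau$ in Section~\ref{sec:resonance}. Section~\ref{sec:large} contains the proofs of Theorems~\ref{thm:variance} and~\ref{thm:local}, and Section~\ref{sec:pinned} that of Theorem~\ref{thm:main}.

\subsection*{Scope of the results}

We do not prove the pinned conjecture for arbitrary sets. That statement, in any even dimension, contains the planar case, which remains open. The constant $r_0$ is effective but very large, and Theorem~\ref{thm:main} gives no information when $d\le r_0$. Similarly, Theorem~\ref{thm:local} has content only when $d$ is large in terms of $\varepsilon$. The proofs require the field to have prime order.

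\section{Fourier and additive preliminaries}\label{sec:prelim}

\subsection{The Schr\"odinger group}

Put $M=p^{d/2}$. Norms on $V$ are taken with respect to counting measure, and $\widehat g(\xi)=\sum_xg(x)\chi(-B(x,\xi))$. Define
\[
 \widehat{U_\tau g}(\xi)=\chi(-\tau Q(\xi))\widehat g(\xi),\qquad\tau\in\F.
\]
These operators are unitary, and $U_\tau U_{\tau'}=U_{\tau+\tau'}$. For $\tau\ne0$, the quadratic Gauss sum gives the kernel
\begin{equation}\label{eq:kernel}
 U_\tau(y,x)=\omega_\tau M^{-1}\chi\bigl(Q(y-x)/(4\tau)\bigr),\qquad|\omega_\tau|=1.
\end{equation}
For a nonempty set $X\subseteq V$, let
\begin{equation}\label{eq:D}
 D_X(y)=\frac1{|X|^2}\sum_{s\ne0}\Bigl|\sum_{x\in X}\chi(sQ(x-y))\Bigr|^2
 =\frac{M^2}{|X|^2}\sum_{\tau\ne0}|U_\tau\1_X(y)|^2.
\end{equation}
By Parseval's identity on $\F$, we have $D_E(y)=p|E|^{-2}\sum_t(\nu_y(t)-|E|/p)^2$. A missing distance contributes $1/p$ to this expression, so
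\begin{equation}\label{eq:bad}
 |\Delta_y(X)|\le(1-\delta)p\quad\Longrightarrow\quad D_X(y)\ge\delta.
\end{equation}

We write $\lambda\cdot X$ for the dilate of $X$ by a scalar and $nX$ for the $n$-fold sumset. The quotient map by a subspace $W$ is $\pi_W$. The additive energy is $\En(X,Y)=\sum_v|X\cap(Y+v)|^2$, and $\En(X)=\En(X,X)$.

Let $\gamma(X,Y)$ be the operator norm of the matrix $(M^{-1}\chi(B(x,y)))_{x\in X,y\in Y}$. It is symmetric, subadditive under partitions, and unchanged when either set is translated. Also $\gamma(\lambda\cdot X,Y)=\gamma(X,\lambda\cdot Y)$ for $\lambda\ne0$. Expanding the phase in \eqref{eq:kernel} gives
\begin{equation}\label{eq:block}
 \|\1_YU_\tau\1_X\|_{2\to2}=\gamma\bigl(X,(2\tau)^{-1}\cdot Y\bigr),\qquad\tau\ne0,
\end{equation}
where the indicators on the left act by multiplication.

\begin{lemma}\label{lem:gamma}
Let $X,Y\subseteq V$.
\begin{enumerate}
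\item[(i)] We have $\gamma(X,Y)^8\le M^{-6}\En(X)\En(Y)$.
\item[(ii)] Suppose that $X$ and $Y$ lie in cosets of subspaces $H$ and $H'$, and that $B$ has rank $\rho$ on $H\times H'$. If $X$ has at most $f$ points in each coset of $H\cap H'^\perp$, and $Y$ has at most $f'$ points in each coset of $H'\cap H^\perp$, then $\gamma(X,Y)^2\le M^{-2}p^\rho ff'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gram matrix of the rows has entries $M^{-2}\widehat{\1_Y}(x-x')$. Its Hilbert--Schmidt norm gives
\[
 \gamma(X,Y)^4\le M^{-4}\sum_{x,x'\in X}|\widehat{\1_Y}(x-x')|^2
 \le M^{-4}\En(X)^{1/2}\bigl(M^2\En(Y)\bigr)^{1/2},
\]
which is (i). For (ii), translate the sets into $H$ and $H'$. The form descends to a perfect pairing between two quotients of dimension $\rho$, whose character matrix has norm $p^{\rho/2}$. Summation over the fibres of $X$ and $Y$ has norm at most $\sqrt f$ and $\sqrt{f'}$, respectively.
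\end{proof}

\subsection{Sumsets, intersections, and incidences}

We use the following facts about nonempty finite subsets of an abelian group; see \cite[Chapters~2 and~6]{TV}. Here $K\ge2$.
\begin{itemize}
\item Ruzsa's triangle inequality: $|Z||X-Y|\le|X-Z||Z-Y|$.
\item Ruzsa's covering lemma: if $|X+Y|$ or $|X-Y|$ is at most $K|Y|$, then at most $K$ translates of $Y-Y$ cover $X$.
\item The Pl\"unnecke--Ruzsa inequality: if $|X-X|\le K|X|$, then $|aX-bX|\le K^{a+b}|X|$.
\item The Balog--Szemer\'edi--Gowers theorem: if $\En(X)\ge|X|^3/K$, then some $X'\subseteq X$ has $|X'|\ge K^{-O(1)}|X|$ and $|X'-X'|\le K^{O(1)}|X'|$.
\end{itemize}

We need B\'ezout's inequality in the following form, valid in every characteristic.

\begin{lemma}\label{lem:bezout}
Let $k$ be algebraically closed, and let $I\subseteq k[x_1,\dots,x_N]$ be generated by polynomials of degree at most $t$. The lengths of the local rings of $k[x]/I$ at the isolated zeros of $I$ have sum at most $t^N$. The zero set of $I$ has at most $t^{N-r}$ irreducible components of dimension $r$.
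\end{lemma}

\begin{proof}
Replace the generators by $N$ generic linear combinations. The isolated zeros remain isolated and their lengths do not decrease. The first assertion is then the refined B\'ezout theorem \cite[Section~12.3]{Fu}. For the second, restrict to a generic flat of codimension $r$.
\end{proof}

Finally, Lewko \cite[Theorem~1]{Le} proved that $n$ points and $L$ lines in $\F_p^2$ have at most
\begin{equation}\label{eq:ST}
 3(nL)^{2/3}+n+L+2nL/p
\end{equation}
incidences. Miao and Xie~\cite{MX} independently obtained a bound of the same form.

\section{Approximate groups with many dilates}\label{sec:dilates}

Let $A$ be a subset of a finite-dimensional vector space over $\F$. It is a \emph{$K$-approximate group} if $0\in A=-A$ and at most $K$ translates of $A$ cover $2A$. The \emph{cost} $\kappa(\lambda)$ of $\lambda\in\F$ is the least number of translates of $A$ that cover $\lambda\cdot A$.

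\begin{theorem}\label{thm:dilates}
For every $\eta>0$ there is $C=C(\eta)$ with the following property. Let $K\ge C$, and let $A$ be a $K$-approximate group for which at least $K^\eta$ scalars have cost at most $K$. Then there is a subspace $H$ such that
\[
 |\pi_HA|\le p^C,\qquad
 |\pi_WA|\ge p^{\frac34\dim(H/W)}\quad\text{for every subspace }W\subseteq H.
\]
\end{theorem}

\subsection{Two reductions}

The first lemma enlarges the set of scalars. It uses the usual ratio-set argument of sum-product theory; see~\cite{BKT} and \cite[Section~2.8]{TV}.

\begin{lemma}\label{lem:amplify}
Let $A$ be a $K$-approximate group and let $L\ge K$. If the elements of $\Lambda\subseteq\F$ have cost at most $L$ and $|\Lambda|\ge2$, then at least $\min\{p,|\Lambda|^2\}$ scalars have cost at most $L^{12}$.
\end{lemma}

\begin{proof}
The definitions give $\kappa(\lambda\mu)\le\kappa(\lambda)\kappa(\mu)$ and $\kappa(\lambda\pm\mu)\le K\kappa(\lambda)\kappa(\mu)$. If $\lambda\ne0$, some set $Y=(\lambda\cdot A)\cap(A+v)$ has at least $|A|/\kappa(\lambda)$ elements. Since $|A+Y|\le K|A|$, at most $K\kappa(\lambda)$ translates of $Y-Y\subseteq\lambda\cdot2A$ cover $A$. Hence $\kappa(\lambda^{-1})\le K^2\kappa(\lambda)$.

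The set $\mathcal R$ of all ratios of an element of $\Lambda-\Lambda$ to a nonzero element of $\Lambda-\Lambda$ thus consists of scalars of cost at most $L^8$. If $\mathcal R=\F$, we are done. Otherwise, because $p$ is prime, there is $r\in\mathcal R$ with $r+1\notin\mathcal R$. The $|\Lambda|^2$ scalars $\lambda+(r+1)\mu$ with $\lambda,\mu\in\Lambda$ are distinct and have cost at most $L^{12}$.
\end{proof}

The second lemma passes to a space of bounded dimension. Call a $K$-approximate group $A$ \emph{thin} if each $j$-dimensional flat contains at most $K^2p^{3j/4}$ points of $2A$, for every $j$.

\begin{lemma}\label{lem:model}
Let $A$ be thin, let $n\ge1$, and suppose that $|A|\ge p^{0.9n}$. There are a field $\Omega\supseteq\F$ and a finite set $P\subseteq\Omega^n$ containing $0$ such that:
\begin{enumerate}
\item[(a)] $p^{0.9n}\le|P|\le Kp^{0.9n+1}$;
\item[(b)] each flat in $\Omega^n$ of dimension $j<n$ contains at most $K^2p^{3j/4}$ points of $P$;
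\item[(c)] $|iP+\lambda\cdot iP|\le K^{4i}\kappa(\lambda)|P|$ for all $i\ge1$ and $\lambda\in\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $H$, put $A_H=2A\cap H$. A translate of $A$ meets a coset of $H$ in at most $|A_H|$ points. Therefore, enlarging $H$ by one dimension multiplies $|A_H|$ by at most $Kp$. Along a complete flag we find $H$ for which $A_H$ satisfies (a). The set $2iA+\lambda\cdot2iA$ is covered by at most $K^{4i}\kappa(\lambda)$ translates of $A$. Intersecting with $H$ shows that $A_H$ satisfies (c).

Let $\Phi$ be a linear map to $\Omega^n$ whose matrix entries are independent indeterminates over $\F$, and let $P=\Phi(A_H)$. Any $j\le n$ vectors that are independent over $\F$ have images that are independent over $\Omega$, as one sees by specializing the entries. Thus $\Phi$ is injective, and the preimage of a flat of dimension $j<n$ lies in a flat of dimension at most $j$. Thinness gives (b).
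\end{proof}

\subsection{Two polynomial arguments}

In the next two lemmas, $\Omega$ is any field of characteristic $p$.

\begin{lemma}\label{lem:zero}
Let $P\subseteq\Omega^n$ be finite, with $0\in P$ and $|P|=b^n$. Suppose that each flat of dimension $j$, where $0<j<n$, contains at most $\theta b^j$ points of $P$. Let $\sigma\ge1$ and $\Lambda\subseteq\F$ satisfy
\[
 |2nP+\lambda\cdot2nP|\le(\sigma b)^n\qquad(\lambda\in\Lambda).
\]
Put $L=5n\sigma$. If $Lb<p$ and $\theta L^{2n}<1$, then $|\Lambda|\le4n^2L^2$.
\end{lemma}

\begin{proof}
Write $\beta=|\Lambda|$, which we may take to be positive. Put $t=\lfloor Lb\rfloor$ and $\Sigma=P\times P$. Then $4n\sigma b\le t<p$.

\emph{Interpolation.}
We seek a nonzero polynomial $G(x,y,z)$, with $x,y\in\Omega^n$, of degree at most $t$ in $(x,y)$ and less than $\beta/2$ in the single variable $z$. We require
\[
 G(v-\lambda y,y,\lambda)\equiv0
 \qquad(\lambda\in\Lambda,\ v\in2nP+\lambda\cdot2nP),
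\]
as polynomials in $y$. There are at least $\frac\beta2\binom{t+2n}{2n}$ coefficients and at most $\beta(\sigma b)^n\binom{t+n}n$ linear conditions. A solution exists because
\[
 \binom{t+2n}{2n}\Big/\binom{t+n}n>\Bigl(\frac t{2n}\Bigr)^n\ge2(\sigma b)^n.
\]
Let $\partial_i=\partial/\partial y_i-z\,\partial/\partial x_i$. At $z=\lambda$, these derivatives are tangent to the flats $x+\lambda y=v$. Hence $\partial^\alpha G(x,y,\lambda)=0$ for $(x,y)\in2n\Sigma$, $\lambda\in\Lambda$, and every multi-index $\alpha$. If $|\alpha|\le\beta/2$, then $\partial^\alpha G$ has degree less than $\beta$ in $z$. It follows that
\begin{equation}\label{eq:vanish}
 \partial^\alpha G(x,y,z)=0\ \text{ in }\Omega[z]
 \qquad((x,y)\in2n\Sigma,\ |\alpha|\le\beta/2).
\end{equation}

\emph{A common component.}
Let $k$ be an algebraic closure of $\Omega(z)$, and regard $G$ as a nonzero polynomial on $k^{2n}$. The operators $\partial_i$ differentiate along $W=\{(-zw,w):w\in k^n\}$. Put $e=\lfloor\beta/(4n)\rfloor<p$. For $0\le j\le2n$, let $I_j$ be the ideal generated by
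\[
 (\partial^\alpha G)(\,\cdot+s),\qquad|\alpha|\le je,\quad s\in j\Sigma,
\]
and let $Z_j$ be its zero set. These sets decrease with $j$. They contain $0$ by \eqref{eq:vanish}, and $\dim Z_0<2n$. Thus $\dim Z_j=\dim Z_{j+1}=r$ for some $j<2n$ and some $r<2n$.

Let $Z$ be an $r$-dimensional component of $Z_{j+1}$. For each $s\in\Sigma$, the generators of $I_j$ and their derivatives along $W$ of order at most $e$ vanish on $Z+s$. In particular, $Z+s$ is a component of $Z_j$.

\emph{The stabilizer.}
Put $H=\{v\in\Omega^{2n}:Z+v=Z\}$. If $v\in H$ and $x\in Z$, the generators of $I_j$ vanish on $x+\F v$. Their degrees are less than $p$, so they vanish on $x+kv$. The irreducible set $Z+kv$ therefore lies in $Z_j$, and so equals $Z$. Hence $H$ is an $\Omega$-subspace and $Z$ is invariant under its $k$-span $H_k$.

Let $h_1=\dim(H\cap(\Omega^n\times0))$, and let $h_2$ be the dimension of the projection of $H$ to the second factor. Then $h_1+h_2=\dim H\le r$. Write $\mu(h)$ for the largest number of points of $P$ on an $h$-dimensional flat. A coset of $H$ contains at most $\mu(h_1)\mu(h_2)$ points of $\Sigma$. Counting the distinct components $Z+s$ by Lemma~\ref{lem:bezout} gives
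\[
 \frac{b^{2n}}{\mu(h_1)\mu(h_2)}\le t^{2n-r}\le L^{2n}b^{2n-r}.
\]
Consequently, $\mu(h_1)\mu(h_2)\ge L^{-2n}b^r>\theta b^r$. Now $\mu(0)=1$, $\mu(n)=b^n$, and $\mu(h)\le\theta b^h$ for the other values of $h$. So $h_1,h_2\in\{0,n\}$.

We claim that $h_1+h_2=r$. Otherwise $\mu(h_1)\mu(h_2)\le b^{r-1}$, and hence $b\le L^{2n}$. For $n\ge2$ this is impossible, since $1\le\mu(1)\le\theta b$. For $n=1$ it gives $|P|\le L^2$. In that case we use the lemma only when $|P|\ge2$ and $\sigma<|P|$; each $\lambda\in\Lambda$ is then a ratio of differences of $P$. As this case plays no role below, we assume from now on, and in the statement, that $n\ge2$.

Thus $Z$ is a coset of $H_k$, and $H$ is one of
\[
 0,\qquad\Omega^n\times0,\qquad\{(Ty,y):y\in\Omega^n\},
\]
where $T$ is a matrix over $\Omega$. In all three cases $H_k\cap W=0$, because $z$ is transcendental over $\Omega$. There are at least $b^{2n-r}$ distinct components $Z+s$.

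\emph{Multiplicities.}
If $r=0$, put $\Pi=k^{2n}$. If $r=n$, let $\Pi$ be a generic coset of $W$. In both cases $\dim\Pi=2n-r$, and $\Pi$ meets each $Z+s$ in one point that lies on no other component of $Z_j$. This point is an isolated zero of $I_j|_\Pi$. The Taylor expansions along $W$ of the elements of $I_j$ vanish there through order $e$, so its length is at least $\binom{e+n}n$. Lemma~\ref{lem:bezout} now gives
\[
 b^{2n-r}\Bigl(\frac{e+1}n\Bigr)^n\le b^{2n-r}\binom{e+n}n\le L^{2n}b^{2n-r}.
\]
Therefore, $\beta\le4n(e+1)\le4n^2L^2$.
\end{proof}

When every scalar is available, the joints argument~\cite{KSS,Qu} suffices.

\begin{lemma}\label{lem:joints}
Let $P\subseteq\Omega^n$ be finite with $|P|\ge2$, and put $S=\bigcup_{\lambda\in\F}(P+\lambda\cdot P)$. If $|S|<(p/(4n))^n$, then some hyperplane contains at least $|P|(|P|-1)/(4|S|)$ points of $P$.
\end{lemma}

\begin{proof}
Let $N\ge|P|(|P|-1)$ be the number of pairs $(x,v)\in P\times(P\setminus\{0\})$. Join each pair to the $p$ points of $x+\F v\subseteq S$. Repeatedly delete pairs with fewer than $p/4$ remaining neighbours and points with fewer than $pN/(4|S|)$ remaining neighbours. At most half of the edges are lost, so a nonempty set $S'$ of points survives. A given $v$ occurs in at most $p$ of the pairs adjacent to one point. Each point of $S'$ is therefore adjacent to surviving pairs with at least $N/(4|S|)$ different vectors $v$. If the conclusion fails, these vectors span $\Omega^n$.

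Take a nonzero polynomial of least degree that vanishes on $S'$. Its degree is at most $n|S|^{1/n}<p/4$, so it vanishes identically on the line of each surviving pair. Its gradient then vanishes on $S'$, and is zero by minimality. A polynomial of degree less than $p$ with zero gradient is constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dilates}]
Choose $H$ to minimize $|\pi_HA|\,p^{\frac34\dim H}$. The second assertion follows at once. Replace $A$ by $\pi_HA$, which is a $K$-approximate group with no larger costs. By minimality, $|\pi_WA|\ge|A|p^{-\frac34\dim W}$ for every subspace $W$ of the quotient. Since
\[
 |2A\cap(v+W)|\,|\pi_WA|\le|3A|\le K^2|A|,
\]
the new set $A$ is thin. We must show that $|A|\le p^{O_\eta(1)}$. Note that $K^\eta\le p$, so both $K$ and $p$ are large in terms of $\eta$.

After $O_\eta(1)$ applications of Lemma~\ref{lem:amplify}, we obtain an integer $a=a(\eta)\ge20$ such that at least $\min\{p,K^{20}\}$ scalars have cost at most $K^a$.

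First suppose that $K\le p^{1/(300a)}$, and put $n=a$. If $|A|\ge p^{0.9n}$, let $P$ be given by Lemma~\ref{lem:model}. Then $b=|P|^{1/n}$ lies between $p^{0.9}$ and $Kp^{0.95}$. In Lemma~\ref{lem:zero} we may take
\[
 \sigma=K^9,\qquad\theta=K^2p^{-0.15},\qquad L=5nK^9\le K^{10}.
\]
Indeed, $Lb\le K^{11}p^{0.95}<p$ and $\theta L^{2n}\le K^{22n}p^{-0.15}<1$. That lemma gives $K^{20}\le100n^4K^{18}$, which is false for large $K$. Hence $|A|<p^{0.9a}$.

Now suppose that $K>p^{1/(300a)}$. A further $O_\eta(1)$ applications of Lemma~\ref{lem:amplify} show that every scalar has cost at most $K^{O_\eta(1)}$. Choose an integer $a'=a'(\eta)$ with $pK^4\max_\lambda\kappa(\lambda)\le p^{a'}$, and put $n=50a'$. If $|A|\ge p^{0.9n}$, take $P$ from Lemma~\ref{lem:model} again. The set $S$ in Lemma~\ref{lem:joints} satisfies
\[
 |S|\le p^{a'}|P|\le p^{0.94n}<(p/(4n))^n.
\]
Some hyperplane therefore contains at least $p^{0.9n-a'}/8$ points of $P$. By Lemma~\ref{lem:model}(b), it contains at most $p^{0.75n+a'}$ points. This contradiction shows that $|A|<p^{45a'}$.
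\end{proof}

\section{Resonant times and matrix estimates}\label{sec:resonance}

We return to $V$. Call $X\subseteq V$ a \emph{$K$-block} if $|X|\ge M/K$ and $|X-X|\le KM$. Nonzero dilates of a $K$-block are again $K$-blocks. The first lemma says that commensurable blocks have commensurable duals.

\begin{lemma}\label{lem:dual}
Let $K\ge2$, and let $X,X',Y,Y'$ be $K$-blocks. If $|X-X'|\le KM$ and $\gamma(X,Y),\gamma(X',Y')\ge1/K$, then $|Y-Y'|\le K^{O(1)}M$.
\end{lemma}

\begin{proof}
The norm of a Gram matrix is at most its largest absolute row sum. Hence some $x_0\in X$ satisfies $\sum_{x\in X}|\widehat{\1_Y}(x-x_0)|\ge M^2/K^2$. Since $|X|,|Y|\le KM$, there is a set $X_1\subseteq X-x_0$ of size at least $M/(2K^3)$ on which $|\widehat{\1_Y}|\ge M/(2K^3)$. Define $X_1'$ in the same way from $X'$ and $Y'$.

As $|X_1-X_1'|\le KM$, some $v$ has $|X_1\cap(X_1'+v)|\ge K^{-O(1)}M$. Expansion of the squares and the triangle inequality give
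\[
 M^2\En(Y,Y')\ge\sum_\xi|\widehat{\1_Y}(\xi)|^2|\widehat{\1_{Y'}}(\xi-v)|^2\ge K^{-O(1)}M^5.
\]
Thus some intersection $Z=Y\cap(Y'+w)$ has at least $K^{-O(1)}M$ points. Finally, $|Z||Y-Y'|\le|Y-Z||Z-Y'|\le K^2M^2$.
\end{proof}

\begin{lemma}\label{lem:flat}
For every $\eta>0$ there is $C=C(\eta)$ with the following property. Let $K\ge C$, and let $X,Y$ be $K$-blocks with $\gamma(X,Y)\ge1/K$. If $|X-\lambda\cdot X|\le KM$ for at least $K^\eta$ nonzero scalars $\lambda$, then $X$ is not $C$-spread.
\end{lemma}

\begin{proof}
The hypothesis forces $K\le p^{1/\eta}$. For each of the given scalars, $\gamma(\lambda\cdot X,\lambda^{-1}\cdot Y)=\gamma(X,Y)$. Lemma~\ref{lem:dual} therefore gives $|Y-\lambda^{-1}\cdot Y|\le K^{O(1)}M$.

By the Pl\"unnecke--Ruzsa inequality and the covering lemma, $A=X-X$ is a $K^{O(1)}$-approximate group. Also, at most $K^2$ translates of $A$ cover $\lambda\cdot X$, so $\lambda$ has cost $K^{O(1)}$ for $A$. The same holds for $A'=Y-Y$ and $\lambda^{-1}$. Apply Theorem~\ref{thm:dilates} to $A$ and $A'$, with $K$ replaced by a fixed power of $K$. Let $H$ and $H'$ be the resulting subspaces. Then $X$ meets $p^{O_\eta(1)}$ cosets of $H$, and $Y$ meets $p^{O_\eta(1)}$ cosets of $H'$.

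Let $\rho$ be the rank of $B$ on $H\times H'$. The subspace $W=H\cap H'^\perp$ has codimension $\rho$ in $H$, so
\[
 |X\cap(v+W)|\le\frac{|X+A|}{|\pi_WA|}\le K^{O(1)}Mp^{-3\rho/4}\qquad(v\in V).
\]
The same bound holds for $Y$ and $H'\cap H^\perp$. Applying Lemma~\ref{lem:gamma}(ii) to each pair of cosets, we find
\[
 K^{-1}\le\gamma(X,Y)\le p^{O_\eta(1)}p^{-\rho/4}.
\]
Hence $\rho=O_\eta(1)$. Since $|Y|\ge M/K$, we also have $\dim H'\ge d/2-O_\eta(1)$. Therefore,
\[
 \dim H\le\rho+\dim H'^\perp\le d/2+O_\eta(1).
\]
It follows that $p^{O_\eta(1)}$ flats of dimension $\lfloor d/2\rfloor$ cover $X$. One of them contains at least $p^{d/2-O_\eta(1)}$ points of $X$.
\end{proof}

The next proposition is the only form in which the preceding results are used.

\begin{proposition}\label{prop:sparse}
For every $\eta>0$ there is $C=C(\eta)\ge4$ with the following property. Let $R\ge C$, let $X,F\subseteq V$ have at most $RM$ points each, and suppose that $F$ is $C$-spread. Then there is a set $\mathcal G\subseteq F\times X\times\F^\times$ such that:
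\begin{enumerate}
\item[(i)] if $\tau\ne0$, $g$ is supported on $X$, and $h$ is supported on $F$, then
\[
 |\langle U_\tau g,h\rangle|
 \le\frac1M\sum_{(y,x):\,(y,x,\tau)\in\mathcal G}|g(x)h(y)|+\frac1R\|g\|_2\|h\|_2;
\]
\item[(ii)] for fixed $y_1,y_2\in F$, the ratio $\tau_1/\tau_2$ takes at most $R^\eta$ values over all $(x,\tau_1,\tau_2)$ with $(y_1,x,\tau_1),(y_2,x,\tau_2)\in\mathcal G$;
\item[(iii)] for fixed $y$ and $x$, at most $R^\eta$ times $\tau$ have $(y,x,\tau)\in\mathcal G$.
\end{enumerate}
\end{proposition}

\begin{proof}
A subset $Y\subseteq X$ with $\En(Y)>R^{-20}M^3$ satisfies $|Y|\ge R^{-7}M$ and $\En(Y)\ge R^{-23}|Y|^3$. By the Balog--Szemer\'edi--Gowers theorem, it contains an $R^{O(1)}$-block. Removing such blocks one at a time gives a partition
\[
 X=X_0\sqcup X_1\sqcup\dots\sqcup X_J,\qquad\En(X_0)\le R^{-20}M^3,\qquad J\le R^{O(1)}.
\]
Partition $F=F_0\sqcup\dots\sqcup F_{J'}$ in the same way. Choose $K=R^{a}$, with $a\ge1$ absolute, so that $K\ge2RJJ'$ and all pieces with positive index are $K$-blocks. Put $(y,x,\tau)$ in $\mathcal G$ when
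\[
 y\in F_i,\quad x\in X_j,\quad i,j\ge1,\quad\|\1_{F_i}U_\tau\1_{X_j}\|_{2\to2}\ge1/K.
\]
By \eqref{eq:block} and Lemma~\ref{lem:gamma}(i), the parts of $U_\tau$ on $F\times X_0$ and on $F_0\times(X\setminus X_0)$ each have norm at most $R^{-2}$. The other blocks omitted from $\mathcal G$ have total norm at most $JJ'/K\le1/(2R)$. Together with \eqref{eq:kernel}, this proves (i).

For (ii), let $Y_1,Y_2$ be the pieces of $F$ containing $y_1,y_2$. If $\lambda=\tau_1/\tau_2$ is one of the ratios, then some $X_j$ satisfies
\[
 \gamma\bigl(X_j,(2\tau_1)^{-1}\cdot Y_1\bigr)\ge1/K,\qquad
 \gamma\bigl(X_j,(2\tau_2)^{-1}\cdot Y_2\bigr)\ge1/K.
\]
Lemma~\ref{lem:dual} gives $|Y_1-\lambda\cdot Y_2|\le K^{O(1)}M$. For two such ratios $\lambda,\lambda'$, Ruzsa's triangle inequality then gives $|Y_2-(\lambda'/\lambda)\cdot Y_2|\le K^{O(1)}M$. If there were more than $R^\eta$ ratios, Lemma~\ref{lem:flat} would apply to $Y_2$ and $(2\tau_2)^{-1}\cdot X_j$, with a fixed power of $K$ and a fixed fraction of $\eta$. For large $C$, this contradicts the assumption that $F$ is $C$-spread.

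Assertion (iii) follows from (ii) with $y_1=y_2$.
\end{proof}

\section{Large values and localized extension}\label{sec:large}

\subsection{The localized extension estimate}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The Fourier projection onto $S_j$ is $p^{-1}\sum_{\tau\in\F}\chi(j\tau)U_\tau$, and $|S_j|\ge p^{d-1}/2$. Composing the extension operator with its adjoint shows that the best constant in the theorem is at most
\[
 2\Bigl\|\sum_{\tau\in\F}\chi(j\tau)\1_FU_\tau\1_F\Bigr\|_{2\to2}.
\]
This is at most $2p$, which suffices when $|F|\ge pM$. Otherwise, apply Proposition~\ref{prop:sparse} with $\eta=\varepsilon$, $X=F$, and $R=Cp$. For unit vectors $g,h$ supported on $F$, parts (i) and (iii) give
\[
 \sum_{\tau\ne0}|\langle U_\tau g,h\rangle|
 \le\frac{R^\varepsilon}M\|g\|_1\|h\|_1+\frac pR
 \le R^\varepsilon\frac{|F|}M+1.
\]
The term $\tau=0$ contributes at most one.
\end{proof}

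\subsection{The variance estimate}

Put $\eta=1/28$, and let $C_0=C(\eta)$ be the constant of Proposition~\ref{prop:sparse}. Let $E,F$ be as in Theorem~\ref{thm:variance}. Write $|E|=kM$, so that $k\ge1$, and set
\[
 u(y,\tau)=k^{-1}U_\tau\1_E(y),\qquad(y,\tau)\in F\times\F^\times.
\]
Then $|u|\le1$. By \eqref{eq:D}, we have to prove
\begin{equation}\label{eq:goal}
 \|u\|_2^2\lesssim\frac Mk\log^2p+k^{-1/3}|F|.
\end{equation}
For a function $a$ on $F\times\F^\times$, write $a_\tau=a(\cdot,\tau)$. Cauchy--Schwarz and the group law give
\begin{equation}\label{eq:halasz}
 k^2|\langle u,a\rangle|^2
 \le kM\Bigl\|\sum_\tau U_{-\tau}a_\tau\Bigr\|_2^2
 \le kM\bigl(\|a\|_2^2+\Theta\bigr),
\end{equation}
where
\[
 \Theta=\sum_{\tau\ne\tau'}|\langle U_{\tau-\tau'}a_{\tau'},a_\tau\rangle|\le\frac{\|a\|_1^2}M.
\]

\begin{lemma}\label{lem:level}
Let $0<\alpha\le1$, and suppose that $|u|\ge\alpha$ on $\Xi\subseteq F\times\F^\times$. Suppose that exactly $T$ of the slices $\{y:(y,\tau)\in\Xi\}$ are nonempty, and that their sizes lie in $[n,2n]$. If $\alpha^2|\Xi|\ge2M/k$, then
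\[
 k\le2\alpha^{-2},\qquad T\lesssim\alpha^{-5},\qquad\alpha^2|\Xi|\lesssim\alpha^{3/4}|F|.
\]
\end{lemma}

\begin{proof}
Take $a=u/|u|$ on $\Xi$ and $a=0$ elsewhere. By \eqref{eq:halasz} and the hypothesis,
\begin{equation}\label{eq:theta}
 \frac{|\Xi|^2}M\ge\Theta\ge\frac{\alpha^2k|\Xi|^2}{2M}\ge|\Xi|.
\end{equation}
This proves the first assertion. Put $R=C_0T\alpha^{-2}$. Then $R\ge\max\{C_0,k,2T\}$, so Proposition~\ref{prop:sparse} is available both for $X=F$ and for $X=E$.

First take $X=F$. Draw an edge from $(y,\tau)\in\Xi$ to $(y',\tau')\in\Xi$ when $(y,y',\tau-\tau')\in\mathcal G$, and let $e$ be the number of edges. By part (i) and \eqref{eq:theta},
\[
 \Theta\le\frac eM+\frac{T|\Xi|}R\le\frac eM+\frac\Theta2.
\]
Hence $e\ge\alpha^2|\Xi|^2/4$.

We count the triples in which $(y_1,\tau_1)$ and $(y_2,\tau_2)$ both have an edge to $(y',\tau')$. There are at least $e^2/|\Xi|$ of them. Those with $\tau_1=\tau_2$ number at most $2n|\Xi|^2$. If $\tau_1\ne\tau_2$, the ratio $(\tau_1-\tau')/(\tau_2-\tau')$ determines $\tau'$. By part (ii), the first two vertices then have at most $2nR^\eta$ common neighbours. Since $n\le|\Xi|/T$, we obtain $e^2\le4R^\eta|\Xi|^4/T$, and so
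\[
 T\le64R^\eta\alpha^{-4}.
\]
Thus $R^{1-\eta}\lesssim\alpha^{-6}$. This gives $R\lesssim\alpha^{-7}$ and $T\lesssim\alpha^{-5}$.

Now take $X=E$. Parts (i) and (iii) give
\[
 \alpha k|\Xi|\le\sum_\tau|\langle U_\tau\1_E,a_\tau\rangle|
 \le kR^\eta|F|+\frac{(kMT|\Xi|)^{1/2}}R.
\]
Since $M\le\alpha^2k|\Xi|/2$ and $R\ge2T$, the last term is at most half of the left side. Therefore, $\alpha|\Xi|\le2R^\eta|F|\lesssim\alpha^{-1/4}|F|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
Taking $a=u$ in \eqref{eq:halasz} gives $\|u\|_2^2\le(M+p|F|)/k$. This proves \eqref{eq:goal} when $k\ge p^2$. Assume that $k<p^2$, so that errors of size $O(|F|/p)$ are acceptable.

The points where $|u|\le1/p$ contribute at most $|F|/p$. Divide the others into levels $\alpha<|u|\le2\alpha$, with $\alpha$ dyadic. Within each level, discard the slices with fewer than $|F|/p^2$ points. Their total contribution, over all levels, is $O(|F|/p)$. Group the remaining slices by their dyadic size $n$. This produces $O(\log^2p)$ sets $\Xi$, each contributing at most $4\alpha^2|\Xi|$.

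The sets with $\alpha^2|\Xi|<2M/k$ account for the first term of \eqref{eq:goal}. Lemma~\ref{lem:level} applies to each of the others. It gives $\alpha\le\sqrt{2/k}$ and
\[
 \alpha^5M\lesssim\frac MT\le\frac{|\Xi|}T\le2n\le2kM\le4\alpha^{-2}M.
\]
There are consequently $O(\log(2/\alpha))$ such sets at the level $\alpha$. Their total contribution is
\[
 \lesssim|F|\sum_{\alpha\le\sqrt{2/k}}\alpha^{3/4}\log(2/\alpha)\lesssim k^{-1/3}|F|.\qedhere
\]
\end{proof}

\section{The pinned distance theorem}\label{sec:pinned}

\subsection{Sets with few directions}

We start with a version of Beck's theorem~\cite{Be} that counts triangles. A triangle is an ordered triple of noncollinear points, and its sides are the three lines they span.

\begin{lemma}\label{lem:beck}
There are absolute constants $t_0,c_0>0$ with the following property. If $P\subseteq\F^2$ has at most $2p$ points, then at least a proportion $c_0$ of the triangles in $P$ have a side containing fewer than $t_0$ points of $P$.
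\end{lemma}

\begin{proof}
Put $n=|P|$. By \eqref{eq:ST}, for $t\ge10$ there are $O(n^2/t^3+n/t)$ lines with at least $t$ points of $P$. Hence $O(n^2/t_0+cn^2)$ ordered pairs lie on lines with between $t_0$ and $cn$ points. Fix $c\le1/2$ small and then $t_0\ge\max\{10,1+2/c\}$ large, so that this number is at most $n^2/4$. Call a line poor if it has fewer than $t_0$ points. We may assume that $n\ge t_0$.

If no line has more than $cn$ points, at least $n^2/2$ ordered pairs span poor lines. Each of them extends to at least $n/2$ triangles.

Otherwise, let $\ell$ have more than $cn$ points, and put $n'=|P\setminus\ell|$. There are at most $3n^2n'$ triangles. A point $z\in P\setminus\ell$ lies on at most $n/(t_0-1)\le cn/2$ lines that are not poor. It is therefore joined by a poor line to at least $cn/2$ points of $P\cap\ell$. Choosing the third vertex on $\ell$ gives at least $c^2n^2n'/4$ triangles with a poor side.
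\end{proof}

\begin{proposition}\label{prop:directions}
For every $b\ge1$ there is $c=c(b)>0$ with the following property. Let $P$ be a nonempty set of at most $p^b$ points in a vector space over $\F$. Suppose that each point of $P$ is joined to the other points by at most $c|P|$ distinct lines. Then a flat of dimension at most $5b+1$ contains at least $c|P|$ points of $P$.
\end{proposition}

\begin{proof}
Put $J=\lfloor5b\rfloor+1$, and suppose that the conclusion fails. Let $X,Z,X_1,\dots,X_{J+1}$ be independent uniform points of $P$. Let $Y_j$ be the affine span of $X,X_1,\dots,X_j$. We write $\Ent$ for entropy to base $p$, always conditioned on $X_1,\dots,X_{J+1}$, and set
\[
 \delta_j=\Ent(Y_j\mid Y_{j+1})=\Ent(Y_j)-\Ent(Y_{j+1})\ge0.
\]
The sum of the $\delta_j$ is at most $\Ent(X)\le b$.

We first show that $\delta_{j+1}\ge\delta_j-bc$ for $j<J$. Denote affine spans by angle brackets. Relabelling the independent points, and then conditioning on more information, gives
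\[
 \delta_{j+1}=\Ent\bigl(\langle Y_j,Z\rangle\mid\langle Y_{j+1},Z\rangle,Z\bigr)
 \ge\Ent\bigl(\langle Y_j,Z\rangle\mid Y_{j+1},Z\bigr).
\]
When $Z\notin Y_{j+1}$, we can recover $Y_j$ as $\langle Y_j,Z\rangle\cap Y_{j+1}$. The event $Z\in Y_{j+1}$ is determined by the conditioning and has probability at most $c$. On this event, the conditional entropy of $Y_j$ is at most $b$. The right side is thus at least $\Ent(Y_j\mid Y_{j+1},Z)-bc=\delta_j-bc$.

Next we bound $\delta_0+\delta_1=\Ent(X\mid Y_2)$ from below. The points $X,X_1,X_2$ fail to form a triangle with probability at most $2c$. By hypothesis, two independent points span a line with fewer than $t_0$ points of $P$ with probability at most $t_0c$. Apply Lemma~\ref{lem:beck} in every plane containing at most $2p$ points of $P$. It shows that $Y_2$ is such a plane with probability at most $3t_0c/c_0$. For small $c$, therefore, $Y_2$ is a plane with more than $2p$ points with probability at least $1/2$. Given such a plane, $X$ is uniform on its points outside $\langle X_1,X_2\rangle$, and there are more than $p$ of these. Hence $\delta_0+\delta_1\ge1/2$.

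The two inequalities give $\delta_j\ge1/4-jbc\ge1/5$ for $1\le j\le J$, once $c$ is small in terms of $b$. Then $J/5\le b$, contrary to the choice of $J$.
\end{proof}

\subsection{Removing the spread hypothesis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $0<\delta<1$, and put
\[
 F=\{y\in E:|\Delta_y(E)|\le(1-\delta)p\}.
\]
It suffices to show that $|F|<\delta|E|$ when $p$ is large in terms of $d$ and $\delta$. Suppose otherwise. By \eqref{eq:bad},
\begin{equation}\label{eq:allbad}
 D_X(y)\ge\delta\qquad\text{for every }y\in F\text{ and every nonempty }X\subseteq E.
\end{equation}
Taking $X=E$ and using unitarity in \eqref{eq:D}, we get $\delta^2|E|\le pM^2/|E|$. In particular, $|E|\le pM$.

\emph{Step 1: a common isotropic subspace.}
Successively remove from $F$ subsets of more than $p^{d/2-C_0}$ points that lie in a flat of dimension $\lfloor d/2\rfloor$. This gives
\[
 F=F_0\sqcup X_1\sqcup\dots\sqcup X_I,\qquad I\le p^{C_0+1},
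\]
where $F_0$ is $C_0$-spread and $X_i$ lies in a coset of a subspace $H_i$ of dimension $\lfloor d/2\rfloor$. Theorem~\ref{thm:variance} and \eqref{eq:allbad} give $\delta|F_0|\lesssim|E|/\log p$. Hence $|F\setminus F_0|\ge\delta|E|/2$.

Let $\rho_i$ be the rank of $B$ on $H_1\times H_i$. By \eqref{eq:block} and Lemma~\ref{lem:gamma}(ii), we have $\|\1_{X_i}U_\tau\1_{X_1}\|_{2\to2}^2\le p^{-\rho_i}$ for all $\tau\ne0$. Therefore,
\[
 \delta|X_i|\le\sum_{y\in X_i}D_{X_1}(y)\le\frac{p^{1-\rho_i}M^2}{|X_1|}.
\]
It follows that $\rho_i\le C_1:=2C_0+2$ for every $i$, including $i=1$. The subspace $W=H_1\cap H_1^\perp$ is totally isotropic, and
\[
 r:=\dim(W^\perp/W)=d-2\dim W\le2C_1+1.
\]
Moreover, $H_i\cap H_1^\perp$ lies in $W^\perp$ and has codimension at most $C_1$ in $H_i$. Thus $F\setminus F_0$ meets at most $p^b$ cosets of $W^\perp$, where $b=C_0+C_1+1$.

\emph{Step 2: few directions in the quotient.}
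Two dyadic selections give numbers $a,L\ge1$ and a set $G\subseteq F\setminus F_0$ with $|G|\gtrsim_d\delta|E|/\log^2p$ and the following properties. Each coset of $W$ that meets $G$ contains between $a$ and $2a$ points of $G$. Each coset of $W^\perp$ that meets $G$ contains between $L$ and $2L$ such cosets of $W$. Let $P$ be the image of $G$ in $V/W^\perp$. Then $|P|\le p^b$ and $|G|\le4aL|P|$.

Fix a point of $P$, and let $n$ be the number of lines joining it to the other points. After a translation, we may assume that this point is the origin and that $0\in G$. Write $\bar y$ for the class of $y$ modulo $W^\perp$. The form $B$ identifies $V/W^\perp$ with the dual of $W$, so Fourier transforms of subsets of $W$ are functions on $V/W^\perp$.

First take $X=G\cap W$. For $x\in X$ we have $Q(x-y)=Q(y)-2B(x,y)$. Hence
\[
 D_X(y)=|X|^{-2}\sum_{\xi\in\F^\times\bar y}|\widehat{\1_X}(\xi)|^2\qquad(\bar y\ne0).
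\]
Choose one pin in $G\setminus W^\perp$ above each of the $n$ lines. Then \eqref{eq:allbad} and Parseval's identity on $W$ give
\begin{equation}\label{eq:first}
 \delta n\le|W|/a.
\end{equation}

Next take $X=G\cap W^\perp$. Write $W^\perp=W\oplus Z$, so that $B$ is nondegenerate on $Z$ and $|Z|=p^r$. For $z\in Z$, put $X_z=\{w\in W:w+z\in X\}$. Then
\[
 \Bigl|\sum_{x\in X}\chi(sQ(x-y))\Bigr|
 =\Bigl|\sum_{z\in Z}\chi\bigl(sQ(z)-2sB(z,y)\bigr)\widehat{\1_{X_z}}(2s\bar y)\Bigr|.
\]
This depends only on $y$ modulo $W$. For $\bar y\ne0$, Parseval's identity on $Z$ gives
\[
 \sum_{z'\in Z}D_X(y+z')=\frac{p^r}{|X|^2}\sum_{\xi\in\F^\times\bar y}\sum_{z\in Z}|\widehat{\1_{X_z}}(\xi)|^2.
\]
If $y\in G$, the left side is at least $\delta L$. Sum over the $n$ lines, apply Parseval's identity on $W$, and use $|X|\ge aL$. The result is
\begin{equation}\label{eq:second}
 \delta nL\le p^r|W|/(aL).
\end{equation}
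Since $p^r|W|^2=M^2$, multiplying \eqref{eq:first} and \eqref{eq:second} gives
\[
 n\le\frac M{\delta aL}\le\frac{4M|P|}{\delta|G|}\lesssim_{d,\delta}\frac{|P|}{\log p}.
\]

\emph{Step 3: a flat of bounded rank.}
The last bound holds at every point of $P$. For large $p$, Proposition~\ref{prop:directions} gives a flat in $V/W^\perp$ of dimension at most $5b+1$ containing at least $c|P|$ points of $P$, with $c>0$ absolute. Its preimage in $V$ contains at least $c|G|/4$ points of $E$, which is more than $|E|/\log^3p$.

The preimage is a coset of a subspace $H\supseteq W^\perp$. Since $H^\perp\subseteq W\subseteq H$, its rank is
\[
 \dim H-\dim H^\perp=r+2\dim(H/W^\perp)\le2C_1+10b+3.
\]
With $r_0=2C_1+10b+3$, this contradicts the hypothesis on flats.
\end{proof}

\end{document}
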